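\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\M}{\mathsf{M}}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{abstract}
Macdonald's identity defines a probability distribution on the reduced words of any permutation.
We show that when the permutations converge to a permuton with positive density, as uniformly random permutations do, the wiring diagram of the random word has a deterministic limit shape that depends only on the permuton.
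The same holds for the shifted weights of Fomin and Kirillov, and deviations from the limit have probability at most $e^{-cn^2}$.
\end{abstract}

\title{Limit shapes for Macdonald's distribution on reduced words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:introduction}

\subsection{Preliminaries}
\label{ssec:preliminaries}
This paper concerns the shape of a random reduced word of a large permutation with no special structure.
Let $s_i$ be the transposition $(i\ i{+}1)$, and let $\ell = \ell(w)$ be the number of inversions of $w \in S_n$.
A \emph{reduced word} of $w$ is a sequence $a = a_1 \dots a_\ell$ with $w = s_{a_1} \cdots s_{a_\ell}$, and $\Red(w)$ is the set of these words.
After $k$ steps, particle $i$ is in position $(s_{a_1}\cdots s_{a_k})^{-1}(i)$.
Its \emph{trajectory} is the function $T_i \in C[0,1]$ that interpolates linearly between the values
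\[
T_i(k/\ell) = \tfrac1n (s_{a_1}\cdots s_{a_k})^{-1}(i).
\]
We record the wiring diagram of $a$ as the probability measure $\Lambda(a) = \frac1n\sum_i \delta_{T_i}$ on $C[0,1]$.

Let $\nu(w) = \Sch_w(1,\dots,1)$, where $\Sch_w$ is the Schubert polynomial.
For an integer $b \geq 0$, let $1^b \times w \in S_{b+n}$ fix $1,\dots,b$ and send $b+i$ to $b+w(i)$.
Macdonald's identity~\cite[(6.11)]{Mac}, applied to $1^b \times w$, says that
\begin{equation}
\label{eq:macdonald}
\mathbb{P}_{w,b}(a) = \frac{(a_1+b)(a_2+b)\cdots(a_\ell+b)}{\ell!\ \nu(1^b\times w)}
\end{equation}
is a probability distribution on $\Red(w)$.
For $b=0$ it is \emph{Macdonald's distribution}, studied by Young~\cite{You}.
The weights with $b>0$ are due to Fomin and Kirillov~\cite{FK}, and for fixed $w$ they approach the uniform distribution as $b \to \infty$.

A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals.
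Permutations $w^{(n)} \in S_n$ \emph{converge} to the permuton $\mu$ if the empirical measures of the points $(T_i(0),T_i(1))$ converge weakly to $\mu$.
Equivalently, the rescaled \emph{rank functions}
\[
r_w(p,q) = \#\{j \leq q : w(j) \leq p\}
\]
converge uniformly to the distribution function of $\mu$.
We call $\mu$ \emph{positive} if it has a density that is positive almost everywhere.

\subsection{Results}
\label{ssec:results}
Our main result says that the permuton determines the whole wiring diagram.
\begin{theorem}
\label{thm:main}
Let $\mu$ be a positive permuton and $0 \leq \kappa < \infty$.
There is a probability measure $\Lambda_{\mu,\kappa}$ on $C[0,1]$ with the following property.
If $w^{(n)} \in S_n$ converges to $\mu$ and $b_n/n \to \kappa$, then for every weak neighborhood $\mathcal U$ of $\Lambda_{\mu,\kappa}$ there is $c>0$ such that
\[
\mathbb{P}_{w^{(n)},b_n}\big(\Lambda(a) \notin \mathcal U\big) \leq e^{-cn^2}
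\]
for all large $n$.
Moreover, for each $t$ there is a function $\gamma_t$, weakly increasing in both arguments, such that $T(t) = \gamma_t(T(0),T(1))$ for $\Lambda_{\mu,\kappa}$-almost every path $T$.
\end{theorem}
In particular, for each $\kappa$ a single limit shape describes almost all permutations.
The intermediate permutation matrices and the space-time distribution of the swaps converge as well.

The heart of the proof is a statement about Schubert polynomials.
Write $w = u\cdot v$, and call $u$ a \emph{left factor} of $w$, if $w=uv$ and $\ell(w) = \ell(u)+\ell(v)$.
For $0<t<1$, the Cauchy identity shows that
\begin{equation}
\label{eq:pi}
\pi_t(u) = t^{\ell(u)}(1-t)^{\ell(v)}\,\frac{\nu(u)\nu(v)}{\nu(w)}
\end{equation}
is a probability distribution on left factors.
Conditioned on $\ell(u)=k$, it is the law of the product of the first $k$ letters under Macdonald's distribution.
We show that all of its large terms look alike.
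\begin{theorem}
\label{thm:cauchy}
Let $w^{(n)}$ and $b_n$ be as in Theorem~\ref{thm:main}, and fix $0<t<1$ and $\varepsilon>0$.
There is $c>0$ such that, for large $n$, any two left factors $u,u'$ of $1^{b_n}\times w^{(n)}$ with $\pi_t(u),\pi_t(u') \geq e^{-cn^2}$ satisfy
\[
\max_{p,q} |r_u(p,q)-r_{u'}(p,q)| \leq \varepsilon n .
\]
\end{theorem}
The argument is geometric.
Each factorization $w = u \cdot v$ gives a system of coordinates on one fixed variety of pairs of matrices.
The leading exponents of regular functions fill out a convex cone, and differentiation shows that most coordinates of a point in the cone can be decreased freely.
In such a cone the Brunn-Minkowski inequality is strict, so two sets of nearly full exponential volume must be close.
If $u$ and $u'$ were far apart, powers of a determinantal ideal would produce two such sets that are not close.

\subsection{Random sorting networks}
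\label{ssec:networks}
A uniformly random reduced word of the reverse permutation is a \emph{random sorting network}.
Angel, Holroyd, Romik and Vir\'ag~\cite{AHRV} conjectured that its trajectories are sine curves in the limit, and Dauvergne~\cite{Dau} proved this.
That work rests on the Edelman-Greene correspondence~\cite{EG} with staircase tableaux.
The difficulty of moving asymptotic information through the correspondence was a motivation for Hamaker and Young~\cite{HY}, who showed that its recording tableau is computed by the Little map~\cite{Lit}.
Young~\cite{You} then used Little bumps to sample from Macdonald's distribution for dominant permutations, and observed limiting curves in simulations.
His bijection was extended to all permutations in~\cite{BHY}.

Limit shapes are also known for standard tableaux of straight and skew shape~\cite{PR,MPT,Sun}.
These are the reduced words of $321$-avoiding permutations, for which~\eqref{eq:macdonald} is uniform.
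In all of these theorems the words correspond to the tableaux of a single shape.
A typical permutation has no such description, and to our knowledge no limit shape was known for its reduced words.

Theorem~\ref{thm:main} does not contain Dauvergne's theorem, and it leaves three things open.
It does not cover the uniform distribution, since our constants degenerate as $\kappa \to \infty$.
It does not cover singular permutons, such as that of the reverse permutation.
Finally, it gives no formula for $\gamma_t$.

Several of our tools are borrowed.
The degeneration behind Section~\ref{sec:cone} is of the kind studied in~\cite{BP,KMS}, and cones of leading exponents are due to Okounkov~\cite{Oko}; see also~\cite{KK}.
Lemma~\ref{lem:knothe} combines Knothe's map~\cite{Kno} with the geometric means of Bollob\'as and Leader~\cite{BL}.
It is close in spirit to the stability theorem of Eldan and Klartag for unconditional bodies~\cite{EK}.
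Lemma~\ref{lem:growth} adapts Setiabrata's proof~\cite{Set} that $\max_w \nu(w)$ has an exponential growth rate.

\subsection{Structure of the paper}
\label{ssec:structure}
Section~\ref{sec:schubert} recalls the facts we need about Schubert polynomials and proves two estimates for them.
Section~\ref{sec:cone} constructs the cone of a factorization and shows that its large subsets are close together.
Section~\ref{sec:compare} compares two different factorizations.
The theorems and their corollaries are proved in Section~\ref{sec:results}.

\section{Two estimates for Schubert polynomials}
\label{sec:schubert}

\subsection{Matrix Schubert varieties}
\label{ssec:msv}
Let $[N] = \{1,\dots,N\}$.
We identify $w \in S_N$ with the matrix that has ones in the positions $(w(j),j)$.
Let $B_-$ and $B_+$ be the lower and upper triangular subgroups of $GL_N(\C)$, and let $U_\pm$ be their unipotent subgroups.
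The \emph{matrix Schubert variety}
\[
X_w = \{g \in \C^{N \times N} : \rank g_{[p]\times[q]} \leq r_w(p,q) \mbox{ for all } p,q\}
\]
is the closure of $B_-wB_+$ and has codimension $\ell(w)$~\cite{Ful}.
We have $X_{w'} \subseteq X_w$ exactly when $r_{w'} \leq r_w$.
An intersection of varieties $X_w$ with $w \in S_N$ is a union of such varieties; see~\cite{Wei}.

An \emph{antidiagonal} is a sequence of cells of a matrix, each strictly northeast of the previous one.
For $D \subseteq [N]^2$, let $\rho_D(p,q)$ be the largest size of an antidiagonal in $[p]\times[q]$ that avoids $D$.
Let $\cD(w)$ be the family of minimal sets $D$ with $\rho_D \leq r_w$.
Knutson and Miller~\cite[Theorems A and B]{KM} show that these are the reduced pipe dreams of $w$, transposed.
Thus there are $\nu(w)$ of them, each has $\ell(w)$ cells, and
\[
\Sch_w(x;y) = \sum_{D \in \cD(w)}\ \prod_{(i,j)\in D}(y_i+x_j)
\]
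is the double Schubert polynomial, with the sign of $y$ reversed.
They also show that it is the multidegree of $X_w$.
That is, if the entry $(i,j)$ is given the weight $y_i+x_j>0$, then the Hilbert series of $\C[X_w]$ at $e^{-\tau}$ is asymptotic to
\begin{equation}
\label{eq:hilbert}
\tau^{-\dim X_w}\,\Sch_w(x;y) \Big/ \prod_{i,j}(y_i+x_j) \qquad \mbox{as } \tau \downarrow 0.
\end{equation}
Finally, the Cauchy identity~\cite{Mac,FS} states that
\begin{equation}
\label{eq:cauchy}
\Sch_w(x;y) = \sum_{w = u\cdot v} \Sch_{u^{-1}}(y)\,\Sch_v(x).
\end{equation}
In particular $\nu(w) = \nu(w^{-1})$, and the numbers~\eqref{eq:pi} sum to one.

\subsection{Balanced perturbations}
\label{ssec:balanced}
The \emph{nilCoxeter algebra} has basis $\partial_w$ for $w \in S_N$, where $\partial_u\partial_v$ is $\partial_{uv}$ if the lengths add and is zero otherwise.
Write $\partial_k = \partial_{s_k}$.
Inequalities in this algebra are coefficientwise.
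Set
\[
A_i(z) = (1+z\partial_{N-1})\cdots(1+z\partial_i), \qquad A(z) = A_1(z), \qquad B(z) = (1+z\partial_1)\cdots(1+z\partial_{N-1}),
\]
so that $B(z) = A(-z)^{-1}$.
By~\cite{FS}, the elements $A_i(z)$ with the same $i$ commute, and $\sum_w \Sch_w(z)\partial_w = A_1(z_1)\cdots A_N(z_N)$.
With $\cN = \sum_w \nu(w)\partial_w$, equation~\eqref{eq:cauchy} gives
\begin{equation}
\label{eq:taylor}
\sum_w \Sch_w(1+z_1,\dots,1+z_N)\,\partial_w = \cN\, A_1(z_1)\cdots A_N(z_N).
\end{equation}
We may expand in Schur polynomials,
\[
A_i(z_1)\cdots A_i(z_k) = \sum_\lambda s_\lambda(z_1,\dots,z_k)\,S_{\lambda,i}.
\]
The coefficients of $S_{\lambda,i}$ count Edelman-Greene tableaux~\cite{EG} with entries at least $i$.
Hence $0 \leq S_{\lambda,i} \leq S_{\lambda,1}$.

\begin{lemma}
\label{lem:rows}
For $0 \leq z<1$ we have $\cN A(z) \leq (1+z)^N\cN$ and $\cN B(z) \leq (1-z)^{-N}\cN$.
Moreover, $\nu(1\times w) \leq 4^N\nu(w)$ for $w \in S_N$.
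\end{lemma}

\begin{proof}
The first inequality follows from~\eqref{eq:taylor}, since $\Sch_w$ has degree less than $N$ in each variable.

The coefficient of $\partial_w$ in $A(z)\cN$ is $\Sch_{1\times w}(z,1,\dots,1)$.
By~\cite{KP}, the polynomial $\Sch_{1 \times w}$ is the character of a module over the Lie algebra of upper triangular matrices, generated by one vector whose weight is the code of $1 \times w$.
The first coordinate of this weight is zero.
The module is therefore generated from its part of first weight zero, which has dimension $\nu(w)$, by the $N$ commuting matrix units $e_{1j}$ with $j>1$.
This gives $\Sch_{1\times w}(z,1,\dots,1) \leq (1-z)^{-N}\nu(w)$.
Reversing products fixes $\cN$ and exchanges $A$ with $B$, so the second inequality follows.
For the third, take $z=1/2$ and use the degree bound again.
\end{proof}

Given $m \leq N/2$, we divide $[N]$ into $m$ intervals, called \emph{blocks}, whose sizes differ by at most one.
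A vector $\phi \in [-1,1]^N$ is \emph{balanced} if its sum over each block is zero.
Our first estimate says that a balanced perturbation has almost no first order effect.

\begin{lemma}
\label{lem:balanced}
There is an absolute constant $C$ such that, for $w \in S_N$, balanced $\phi$ and $0<\varepsilon\leq 1/8$,
\[
\Sch_w(1+\varepsilon\phi) \leq \nu(w)\exp\big(C(\varepsilon/m+m\varepsilon^{4/3})N^2+Cm\big).
\]
\end{lemma}

\begin{proof}
Put $z = \varepsilon\phi$ and consider a block $[i,j]$.
For $k$ in the block, $A_i(z_k) = A_k(z_k)V_k$ with $V_k = (1+z_k\partial_{k-1})\cdots(1+z_k\partial_i)$.
Since $V_k$ commutes with $A_l(z_l)$ for $l>k$,
\[
A_i(z_i)A_{i+1}(z_{i+1})\cdots A_j(z_j) = \Big(\sum_\lambda s_\lambda(z_i,\dots,z_j)S_{\lambda,i}\Big)\,V_j^{-1}\cdots V_i^{-1}.
\]
The factors $V_k^{-1}$ commute with everything coming from later blocks, so in~\eqref{eq:taylor} we can move all of them to the right end.
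There their product is bounded in absolute value by $B(\varepsilon)^{\lceil N/m\rceil}$.
By Lemma~\ref{lem:rows} this costs a factor $e^{C\varepsilon N^2/m}$.
It remains to show, for each block, that
\begin{equation}
\label{eq:block}
\sum_\lambda |s_\lambda(z_i,\dots,z_j)|\,\cN S_{\lambda,1} \leq Ce^{C\varepsilon^{4/3}N^2}\cN.
\end{equation}

Let $\theta = \varepsilon^{1/3}$ and $\alpha = 2\varepsilon/\theta \leq 1/2$.
The power sums of $\phi_i,\dots,\phi_j$ satisfy $p_1=0$ and $|p_k| \leq N$, so
\[
\sum_\lambda \theta^{2|\lambda|}s_\lambda(\phi_i,\dots,\phi_j)^2 = \exp\Big(\sum_{k\geq2}\theta^{2k}p_k^2/k\Big) \leq e^{\theta^4N^2}.
\]
Therefore $|s_\lambda(z_i,\dots,z_j)| \leq e^{\theta^4N^2}(\alpha/2)^{|\lambda|}$.
Suppose the Durfee square of $\lambda$ has side $k$.
The product $A(\alpha)^kB(\alpha)^k$ is a combination of the elements $S_{\lambda,1}$ whose coefficients are hook Schur functions.
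These are nonnegative, and the one indexed by our $\lambda$ is at least $\alpha^{|\lambda|}$.
Lemma~\ref{lem:rows} now gives $\alpha^{|\lambda|}\cN S_{\lambda,1} \leq e^{3Nk\alpha}\cN$.
The sum of $2^{-|\lambda|}$ over partitions with Durfee square $k$ is at most $C2^{-k^2}$, and $\sum_k 2^{-k^2}e^{3Nk\alpha} \leq Ce^{C\alpha^2N^2}$.
This proves~\eqref{eq:block}.
\end{proof}

\subsection{Growth rates}
\label{ssec:growth}
The second estimate lets us compare permutations of different sizes.
Its proof follows the tiling argument of~\cite{Set}, keeping track of the permuton.

\begin{lemma}
\label{lem:growth}
If permutations $u_n \in S_n$, defined for infinitely many $n$, converge to a permuton, then $n^{-2}\log\nu(u_n)$ converges to a limit that depends only on that permuton.
\end{lemma}

\begin{proof}
Let $u_n \in S_n$ and $v_M \in S_M$ converge to the same permuton.
It suffices to show that $\liminf M^{-2}\log\nu(v_M) \geq \limsup n^{-2}\log\nu(u_n)$.
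Pass to a subsequence attaining the upper limit.
Appending fixed points does not change $\nu$, so we may assume that each fixed integer divides all large $n$ and $M$.

Fix $\varepsilon>0$ with $1/\varepsilon$ an integer, and let $p$ range over the multiples of $\varepsilon$ in $(0,1]$.
For $D \in \cD(u_n)$, let $G_{D,p}(i,j)$ be the largest size of an antidiagonal in $(i,pn]\times[j]$ that avoids $D$.
This function is $1$-Lipschitz in each variable.
Sort the sets $D$ by the values of the $G_{D,p}$ on a grid of mesh $\lceil\sqrt n\rceil$, and by their number of cells in each square of that grid.
The largest class $\cD_n$ has $\nu(u_n)e^{-o(n^2)}$ members.
Along a subsequence, the rescaled functions $G_{D,p}$ converge to Lipschitz functions $g_p$, uniformly over $D \in \cD_n$.

By Rademacher's theorem, we can cut $[0,1]^2$ into squares of side $\eta$, with $\varepsilon/\eta$ an integer, so that on all but a fraction $\varepsilon$ of the squares every $g_p$ is within $\varepsilon\eta$ of an affine function.
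Call these squares flat.
Fix a large $n$, so that the rescaled $G_{D,p}$ are within $\varepsilon\eta$ of the $g_p$, and let $M=Kn$ be much larger.
We build sets $\tilde D \subseteq [M]^2$ as follows.
If $Q$ is flat, cut $MQ$ into $K^2$ translates of $nQ$ and fill each with $D \cap nQ$, choosing $D \in \cD_n$ separately for each translate.
If $Q$ is not flat, include all of $MQ$.
This gives at least $(2^{-\varepsilon n^2}|\cD_n|)^{K^2}$ sets, each with at most $\ell(v_M)+3\varepsilon M^2$ cells.

Take an antidiagonal in $[pM]\times[q]$ that avoids $\tilde D$, and join its cells by a monotone lattice path from $(pM,0)$ to $(0,q)$.
Within one translate, the number of its cells is at most the increment of the corresponding $G_{D,p}$ along the path, since antidiagonals can be concatenated.
This exceeds the affine increment by at most $4\varepsilon\eta n$.
Across a whole flat square, the affine increment exceeds that of the rescaled $g_p$ by at most $2\varepsilon\eta M$.
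In the remaining squares there are no cells, and $g_p$ does not decrease along the path.
The path passes through at most $2K/\eta$ translates and $2/\eta$ squares, so
\[
\rho_{\tilde D}(pM,q) \leq Mg_p(0,q/M)+12\varepsilon M.
\]
As $G_{D,p}(0,j) \leq r_{u_n}(pn,j)$, we get $\rho_{\tilde D} \leq r_{v_M}+s$ everywhere, with $s = 15\varepsilon M$.

Now translate $\tilde D$ by $(s,s)$ and add the first $s$ rows and columns.
The resulting set contains a member of $\cD(1^s\times v_M)$ and has $O(\varepsilon M^2)$ further cells.
By Lemma~\ref{lem:rows},
\[
(2^{-\varepsilon n^2}|\cD_n|)^{K^2} \leq e^{O(\varepsilon\log(1/\varepsilon))M^2}\,\nu(1^s\times v_M) \leq e^{O(\varepsilon\log(1/\varepsilon))M^2}\,\nu(v_M).
\]
Let $M \to \infty$, then $n \to \infty$, and then $\varepsilon \to 0$.
\end{proof}

\section{The cone of a factorization}
\label{sec:cone}

Throughout this section $w \in S_N$ is arbitrary and $0<t<1$ is fixed.
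Constants may depend on $t$, but not on $w$ or $N$.

\subsection{Pairs of matrices}
\label{ssec:pairs}
Let $X$ be the closure, in the space of pairs of $N \times N$ matrices, of
\[
\{(g,h) : gh \in B_-wB_+\}.
\]
It is irreducible of dimension $d = 2N^2-\ell(w)$.
Triples of invertible diagonal matrices act on it by $(g,h) \mapsto (\alpha g\beta,\beta^{-1}h\gamma)$.
The ring $R = \C[X]$ is therefore graded by \emph{weights} $W = (W^1,W^2,W^3) \in (\Z^N)^3$.
Here $W^1$ lists the degrees in the rows of $g$, and $W^3$ those in the columns of $h$.
Set
\[
\deg W = t\sum_iW^1_i+(1-t)\sum_jW^3_j, \qquad \Theta = (t(1-t))^{N^2}/\nu(w).
\]
For a vector space $H$ graded by weights and for $\tau>0$, we define
\[
\mass_\tau(H) = \Theta\,\tau^d\sum_W e^{-\tau\deg W}\dim H_W,
\]
and we call $\tau W$ the \emph{scaled weight} of $H_W$.
By~\eqref{eq:hilbert}, every factorization $w = u \cdot v$ satisfies
\begin{equation}
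\label{eq:mass}
\lim_{\tau\to0}\mass_\tau(\C[X_u\times X_v]) = \pi_t(u).
\end{equation}

\begin{lemma}
\label{lem:laplace}
Let $z = (z^1,z^2,z^3) \in (\R^N)^3$ be such that all denominators below are positive. Then
\[
\limsup_{\tau\to0}\Theta\tau^d\sum_We^{-\tau(\deg W+z\cdot W)}\dim R_W
\leq \frac{\Sch_w(1+z^3;z^1)}{\nu(w)}\prod_{i,k}\frac{t}{t+z^1_i+z^2_k}\prod_{k,j}\frac{1-t}{1-t-z^2_k+z^3_j}.
\]
In particular, $\limsup_{\tau \to 0}\mass_\tau(R) \leq 1$.
\end{lemma}

\begin{proof}
Use the denominators as weights for $g_{ik}$ and $h_{kj}$, and introduce a third matrix $f$ with weights $1+z^1_i+z^3_j$.
The variety $Y_0 = \{(g,h,f) : gh+f \in X_w\}$ is isomorphic to $\C^{2N^2}\times X_w$ by a graded change of variables, so~\eqref{eq:hilbert} gives the asymptotics of its Hilbert series.
Intersect $Y_0$ with the $N^2$ hyperplanes $f_{ij}=0$ in turn, each time keeping an irreducible component that contains $X \times \{0\}$.
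The last variety is $X \times \{0\}$, because it is irreducible and its points with $g,h$ invertible lie in $X \times\{0\}$.
The dimension falls by $N^2$ in all, hence by one at each step.
So $f_{ij}$ is a nonzerodivisor at its step, and the Hilbert series is multiplied by at most $\tau$ times the weight of $f_{ij}$.
\end{proof}

For $z \in \R^N$, let $\bar z$ be the vector obtained by averaging $z$ over each of the $m$ blocks.

\begin{definition}
\label{def:good}
Given $\delta>0$ and $m$, a vector $W \in (\R^N)^3$ is \emph{good} if
\[
\|W^1-\bar W^1\|_1, \qquad \|W^3-\bar W^3\|_1, \qquad \sum_k\Big|W^2_k-\frac Nt+\frac N{1-t}\Big|
\]
are all at most $\delta N^2$, and all entries of $\bar W^1$ and $\bar W^3$ lie between $0$ and $4N/(t(1-t))$.
\end{definition}

The good vectors form a compact convex set.
If $W$ is good and $\phi$ is balanced, then $|\phi\cdot W^l| \leq \delta N^2$ for $l=1,2,3$.

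\begin{lemma}
\label{lem:good}
For each $\delta>0$ there are $m$ and $c_1>0$ such that, for large $N$, the part of $R$ whose scaled weight is not good has $\limsup_{\tau\to0}\mass_\tau \leq e^{-c_1N^2}$.
\end{lemma}

\begin{proof}
We combine Lemma~\ref{lem:laplace} with Markov's inequality.
If $\|W^1-\bar W^1\|_1>\delta N^2$, then $-\phi\cdot W^1>\delta N^2/2$ for one of the $2^N$ balanced vectors $\phi = (\bar s-s)/2$ with $s \in \{\pm1\}^N$.
Take $z = (\varepsilon\phi,0,0)$.
Since $\Sch_w(1;z^1) = \Sch_{w^{-1}}(1+z^1)$ and $\sum_i \phi_i = 0$, Lemma~\ref{lem:balanced} bounds the mass of these weights by
\[
2^N\exp\big(-\varepsilon\delta N^2/2+C(\varepsilon/m+m\varepsilon^{4/3}+\varepsilon^2)N^2+Cm\big).
\]
Choose $m \geq 8C/\delta$ and then $\varepsilon$ small.
Next, let $z^1$ be $-t/2$ on a block $I$ and zero elsewhere.
The bound in Lemma~\ref{lem:laplace} is then at most $2^{N|I|}$, so the weights with $\bar W^1>4N/t$ on $I$ have mass at most $(2/e^2)^{N|I|}$.
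The conditions on $W^3$ are symmetric to these.
For $W^2$, take $z = (0,\varepsilon s,0)$ with $s \in \{\pm1\}^N$.
The Schubert factor is $1$, and the exceptional mass is at most $2^N\exp((-\varepsilon\delta+C\varepsilon^2)N^2)$.
\end{proof}

From now on, $m$ is determined by $\delta$ through this lemma.

\subsection{Leading monomials}
\label{ssec:monomials}
Fix a factorization $w = u\cdot v$.
Let $Z_u$ be the variety of tuples $(L,D,E,F,D',U)$, where $D,D'$ are invertible diagonal matrices and
\[
L \in U_-, \qquad E \in U_+\cap u^{-1}U_+u, \qquad F \in U_-\cap vU_-v^{-1}, \qquad U \in U_+.
\]
Its coordinates are the $2N$ \emph{diagonal coordinates} $D_k,D'_k$ and the \emph{unipotent coordinates}, which are the free entries of $L,E,F,U$.
There are $d$ coordinates in all.
Define
\[
\Phi = (LuDEF^{-1},\ FE^{-1}D'vU), \qquad \Psi = (LuDE,\ FD'vU).
\]
Both maps are polynomial in the coordinates.
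The map $\Phi$ sends $Z_u$ into $X$.
By the Bruhat decomposition, $\Psi$ is an isomorphism onto $B_-uB_+\times B_-vB_+$, which is dense in $X_u\times X_v$.

To relate the two maps, let $\sigma_k = N-k$.
On polynomials in $(g,h)$, define the \emph{$\sigma$-degree} by giving $g_{ik}$ degree $\sigma_k$ and $h_{kj}$ degree $0$.
On $Z_u$, give $D_k$ degree $\sigma_k$, give $E_{kl}$ degree $\sigma_l-\sigma_k$, and give the other coordinates degree $0$.
Let $\Sigma = \mathrm{diag}(\zeta^{\sigma_k})$.
Multiplying each coordinate by $\zeta$ to its $\sigma$-degree turns $\Phi$ into $(g_\zeta\Sigma,h_\zeta)$, where
\begin{equation}
\label{eq:family}
\Psi_\zeta = (g_\zeta,h_\zeta) = \big(LuDE\,(\Sigma F^{-1}\Sigma^{-1}),\ F\,(\Sigma^{-1}E^{-1}\Sigma)\,D'vU\big).
\end{equation}
Since $\sigma$ is decreasing, $\Psi_\zeta$ is a polynomial in $\zeta^{-1}$ with constant term $\Psi$.
Thus $\Phi$ is generically an immersion, so it dominates $X$, and $\Phi^*$ embeds $R$ in the polynomial ring on the coordinates.
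It also follows that, for a polynomial $f$ that is homogeneous of $\sigma$-degree $s$,
\begin{equation}
\label{eq:top}
\Phi^*f = \Psi^*f+(\mbox{terms of $\sigma$-degree less than }s),
\end{equation}
where $\Psi^*f$ has $\sigma$-degree $s$ unless $f$ vanishes on $X_u\times X_v$.
Consequently, if we lift linearly independent $\sigma$-homogeneous elements of $\C[X_u\times X_v]$ to polynomials of the same $\sigma$-degrees, the lifts are linearly independent in $R$.

Order the monomials in the coordinates by preferring larger $\sigma$-degree, then smaller total degree in the unipotent coordinates, and then lexicographically.
For nonzero $f \in R$, let $\val_u(f) = (x,y) \in \Z_{\geq0}^d$ be the exponent of the first monomial of $\Phi^*f$.
Here $x = (x_e)$ lists the unipotent exponents and $y$ the diagonal ones.
The values form a semigroup $\Gamma_u$, and a subspace of $R$ of dimension $k$ takes exactly $k$ values.
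Let $C_u \subseteq \R^d$ be the closed convex cone generated by $\Gamma_u$.

The weight $W(\xi)$ and the $\sigma$-degree $\omega(\xi)$ of a monomial are linear functions of its exponent $\xi = (x,y)$.
The coordinate $D_k$ has weight $(\mathbf e_{u(k)},\mathbf e_k,0)$, and $D'_k$ has weight $(0,-\mathbf e_k,\mathbf e_{v^{-1}(k)})$.
The weight of a unipotent coordinate is a root $\mathbf e_i-\mathbf e_j$ in one of the three factors.
Hence $\deg W(\xi)$ depends only on $y$.
On the other hand, $y$ cancels from the left sides below, and for all $\xi \in \R^d$ we have
\begin{align}
\sum_j\big|W^1_{w(j)}(\xi)-W^2_{v(j)}(\xi)-W^3_j(\xi)\big| &\leq 2\|x\|_1, \label{eq:wires}\\
\Big|\omega(\xi)-\sum_i\sigma_{u^{-1}(i)}W^1_i(\xi)\Big| &\leq N\|x\|_1. \label{eq:omega}
\end{align}

Each entry of $\Phi$ is linear in the diagonal coordinates, so the subsets of $C_u$ on which $\deg W$ is bounded are bounded.
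By~\eqref{eq:top}, and because $\Psi$ is birational onto $X_u \times X_v$, the semigroup $\Gamma_u$ generates the group $\Z^d$.
By~\cite[Theorem 1.6]{KK}, it therefore contains all but finitely many lattice points of any closed subcone that meets the boundary of $C_u$ only at the origin.
So $\tau^d$ times counting measure on $\tau\Gamma_u$ converges vaguely to Lebesgue measure on $C_u$.
Let $\M_u$ be the measure on $C_u$ with density
\[
\Theta\,e^{-\deg W(\xi)}.
\]
Call $\xi$ good if $W(\xi)$ is good.
Lemmas~\ref{lem:laplace} and~\ref{lem:good} give
\begin{equation}
\label{eq:total}
\M_u(C_u) \leq 1, \qquad \M_u(\mbox{not good}) \leq e^{-c_1N^2}.
\end{equation}

The next lemma is the reason for our choice of coordinates.

\begin{lemma}
\label{lem:down}
If $(x,y) \in C_u$ and $0 \leq x' \leq x$ coordinatewise, then $(x',y) \in C_u$.
\end{lemma}

\begin{proof}
It suffices to show that if $\val_u(f) = (x,y)$ and $x_e>0$, then $\Gamma_u$ contains the point obtained by decreasing $x_e$ by one.
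Suppose $e$ is the $(k,l)$ entry of one of $L,E,F,U$, and let $e_{kl}$ be the matrix unit.
Multiplying that matrix by $1+se_{kl}$, on the left for $L$ and $F$ and on the right for $E$ and $U$, defines a flow on $Z_u$.
Its vector field $V_e$ is $\sigma$-homogeneous.
It equals the partial derivative in the coordinate $e$ plus terms that preserve the total unipotent degree.
Let $f_0$ be the part of $\Phi^*f$ of top $\sigma$-degree.
Then $V_ef_0$ is nonzero, and its first monomial has the desired exponent.
We must show that $V_ef_0$ is the top part of an element of $\Phi^*R$.

For $L$, $F$ and $U$, the map $\Phi$ carries the flow to a linear flow on $X$.
So $V_e$ preserves $\Phi^*R$, and we may use $V_e\Phi^*f$.

For $E$, consider the vector field $V(g,h) = (ge_{kl},-e_{kl}h)$.
It fixes $gh$, so it acts on $R$.
The isomorphism $(g,h) \mapsto (g\Sigma^{-1},h)$ sends $X$ to the closure $X_\zeta$ of the image of $\Psi_\zeta$, and it sends $\zeta^{\sigma_l-\sigma_k}V$ to
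\[
V_\zeta(g,h) = (ge_{kl},\ -\zeta^{\sigma_l-\sigma_k}e_{kl}h).
\]
As $V_\zeta$ is tangent to $X_\zeta$, it lifts through $\Psi_\zeta$ to a rational vector field on $Z_u$.
Now $k<l$, so $V_\zeta$ is polynomial in $\zeta^{-1}$, and the differential of $\Psi$ is injective.
By Cramer's rule the lift is regular along $\zeta^{-1}=0$.
Its value there is the lift of $(ge_{kl},0)$ through $\Psi$, which is $V_e$.
Comparing leading terms in $\zeta$ shows that the top part of $\Phi^*(Vf)$ is $V_ef_0$.
\end{proof}

\subsection{Large sets are close}
\label{ssec:close}
Lemma~\ref{lem:down} lets us interpolate between two points of $C_u$ in two ways.
Write $\chi(s) = (1+s)/(2\sqrt s) = \cosh(\frac12\log s)$.

\begin{lemma}
\label{lem:knothe}
Let $A,B \subseteq C_u$ be compact convex sets with $\M_u(A),\M_u(B) \geq e^{-H}$.
Then there are $(x,y) \in A$ and $(x',y') \in B$ with
\[
\sum_e\Big(\frac{x_e-x'_e}{x_e+x'_e}\Big)^2 \leq 8H.
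\]
\end{lemma}

\begin{proof}
Let $\rho$ be the density of $\M_u$.
Let $K$ be the Knothe map that sends $\M_u$ conditioned on $A$ to $\M_u$ conditioned on $B$.
It is triangular and increasing, and its diagonal derivatives $K'_i$ satisfy
\[
\rho(\xi)/\M_u(A) = \rho(K\xi)\prod_iK'_i(\xi)\Big/\M_u(B)
\]
almost everywhere.
We refer to~\cite{BKM} for this and for the change of variables formula for increasing triangular maps.

The map $\xi \mapsto (\xi+K\xi)/2$ is triangular and injective, with values in $C_u$.
Its Jacobian is $\prod_i\sqrt{K'_i}\,\chi(K'_i)$, and the density at the image point is $\sqrt{\rho(\xi)\rho(K\xi)}$.
Writing $\mathbb E$ for expectation under $\M_u$ conditioned on $A$, we get from~\eqref{eq:total} that
\[
1 \geq \sqrt{\M_u(A)\M_u(B)}\ \mathbb E\prod_i\chi(K'_i).
\]
Since $\chi \geq 1$, Jensen's inequality gives $\mathbb E\sum_e\log\chi(K'_e) \leq H$, where $e$ runs over the unipotent coordinates.

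Write $\xi = (x,y)$ and $K\xi = (x',y')$, and now use $\sqrt{x_ex'_e}$ in place of $(x_e+x'_e)/2$ for each unipotent coordinate.
By Lemma~\ref{lem:down} the image point still lies in $C_u$, and the density there is unchanged.
The diagonal derivative becomes $\sqrt{K'_e}\,\chi(x_eK'_e/x'_e)$.
The same argument gives $\mathbb E\sum_e\log\chi(x_eK'_e/x'_e) \leq H$.

The inequality $\cosh(a+b) \leq \cosh^2a\,\cosh^2b$ now shows that $\mathbb E\sum_e\log\chi(x'_e/x_e) \leq 4H$.
To finish, note that $\log\chi(s) \geq \frac12\big(\frac{s-1}{s+1}\big)^2$.
\end{proof}

This controls ratios of coordinates.
To control differences, we must rule out a few very large coordinates.

\begin{lemma}
\label{lem:close}
For each $\delta>0$ there is $c_2>0$ such that the following holds for large $N$.
If $A,B \subseteq C_u$ are compact convex sets of good points, each of measure at least $e^{-c_2N^2}$, then there are $(x,y) \in A$ and $(x',y') \in B$ with $\|x-x'\|_1 \leq 121\,\delta N^2$.
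\end{lemma}

\begin{proof}
Let $\eta>0$ be small.
Call $(x,y)$ \emph{light} if $\sum_{e\in I}x_e \leq 60\delta N^2$ for every set $I$ of at most $\eta N^2$ unipotent coordinates.
This is a closed convex condition.

Suppose $(x,y)$ is good but not light.
Then there is a set $I$ of at most $\eta N^2$ coordinates with $\sum_Ix_e>20\delta N^2$, all of whose weights are roots in the same factor $W^l$.
Choose $\phi$ at random by placing $\lfloor k/2\rfloor$ entries $1$ and $\lfloor k/2\rfloor$ entries $-1$ in each block of size $k$, with any remaining entry $0$.
A given root has inner product $2$ with $\phi$ with probability at least $1/9$.
So there are a balanced $\phi$ and $I' \subseteq I$ such that $\sum_{I'}x_e>2\delta N^2$ and every root from $I'$ has inner product $2$ with $\phi$.
Halving the coordinates in $I'$ changes $\phi\cdot W^l$ by more than $2\delta N^2$, and so produces a point that is not good.
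By Lemma~\ref{lem:down}, this halving maps $C_u$ into itself, and it multiplies $\M_u$ by $2^{-|I'|}$.
There are at most $2N^2$ coordinates, so by~\eqref{eq:total} the good points that are not light have measure at most
\[
\sum_{k\leq\eta N^2}\binom{2N^2}{k}2^k\,e^{-c_1N^2} \leq e^{-c_1N^2/2},
\]
once $\eta$ is small enough in terms of $\delta$.

Take $c_2<c_1/2$ and apply Lemma~\ref{lem:knothe} to the light parts of $A$ and $B$, with $H = 2c_2N^2$.
A light point has $\|x\|_1 \leq C_\delta N^2$ for a constant $C_\delta$.
Put $\delta' = \delta/(2C_\delta)$.
The coordinates with $|x_e-x'_e| \leq \delta'(x_e+x'_e)$ contribute at most $\delta N^2$ to $\|x-x'\|_1$.
There are at most $16c_2N^2/\delta'^2$ others, which is less than $\eta N^2$ for small $c_2$.
By lightness they contribute at most $120\delta N^2$.
\end{proof}

\section{Comparing two factorizations}
\label{sec:compare}

\subsection{Lowering a rank}
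\label{ssec:rigid}
In general, a rank function can be lowered by order $N$ at the cost of only $O(N)$ inversions.
We show this cannot happen for our left factors.
Let $w^{(n)}$ and $b_n$ be as in Theorem~\ref{thm:main}, and set $N = n+b_n$ and $w = 1^{b_n}\times w^{(n)}$.

\begin{lemma}
\label{lem:rigid}
For each $\varepsilon>0$ there is $c_0>0$ such that the following holds for large $n$.
If $u$ is a left factor of $w$, and $u^+ \in S_N$ satisfies $r_{u^+} \leq r_u$ and $\max(r_u-r_{u^+}) \geq \varepsilon n$, then $\ell(u^+)-\ell(u) \geq c_0N^2$.
\end{lemma}

\begin{proof}
Suppose not.
Along a subsequence, $\ell(u^+)-\ell(u) = o(N^2)$, and $u,u^+$ converge to permutons $\lambda,\lambda^+$ with distribution functions $F,F^+$.
The difference $G = F-F^+$ is continuous, nonnegative and zero on the boundary of the square, and $g = G(x_0,y_0)>0$ for some point $(x_0,y_0)$.
We have $\ell(u)/N^2 \to \frac12-\int F\,d\lambda$, and likewise for $u^+$.
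Since the marginals are uniform, $\int F\,d\lambda^+ = \int F^+d\lambda$.
Hence $\int G\,d(\lambda+\lambda^+) = 0$, and neither permuton has mass where $G>0$.

For $0<s<g$, let $x(s)$ be the largest $x \leq x_0$ with $G(x,y_0)=s$, and let $y(s)$ be the largest $y \leq y_0$ with $G(x_0,y) = g-s$.
Then $x(s)$ increases and $y(s)$ decreases with $s$.
We claim that
\begin{equation}
\label{eq:additive}
G(x,y) = G(x,y_0)+G(x_0,y)-g \qquad \mbox{on } [x(s),x_0]\times[y(s),y_0].
\end{equation}
Indeed, this identity holds on any rectangle with corner $(x_0,y_0)$ in whose interior $G$ is positive.
Its right side is positive on the stated rectangle except at $(x(s),y(s))$.
So the claim follows by growing a rectangle continuously from $(x_0,y_0)$.

For $s<s'$, equation~\eqref{eq:additive} shows that $G$ vanishes at $(x(s),y(s))$ and $(x(s'),y(s'))$, and equals $s'-s$ at $(x(s'),y(s))$.
As $G \geq 0$ at the fourth corner,
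\[
\lambda\big([x(s),x(s')]\times[y(s'),y(s)]\big) \geq s'-s.
\]
Thus for any $k \geq 2$ and large $n$, there are $k$ groups of at least $gN/(3k)$ particles, starting in disjoint intervals, such that particles in different groups have crossed in $u$.
They have then crossed in $w$, so they are particles of $w^{(n)}$ and the groups also end in disjoint intervals.
In the rescaled picture of $w^{(n)}$, the groups lie in $k$ rectangles whose widths and heights add up to at most $2$.
At least half of these have area at most $4/k^2$.
Letting $n \to \infty$, we find a set of area at most $4/k$ and $\mu$-measure at least $g/6$.
For large $k$ this contradicts the absolute continuity of $\mu$.
\end{proof}

\subsection{Powers of a determinantal ideal}
\label{ssec:ideal}
Let $w = u\cdot v = u'\cdot v'$, and suppose that $r_{u'}(p,q) \geq r_u(p,q)+2\Delta$ for an integer $\Delta \geq 1$.
Let $J$ be the ideal of polynomials in $(g,h)$ generated by the minors of $g_{[p]\times[q]}$ of size $r_u(p,q)+\Delta$.
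Its powers are small in the coordinates of $u$, but they account for much of the mass of $u'$.

\begin{lemma}
\label{lem:slack}
If $f \in J^j$ is homogeneous of $\sigma$-degree $s$ and is nonzero in $R$, then
\[
\omega(\val_u f) \leq s-j\Delta^2.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:top}, it suffices to treat one minor, say with rows $I \subseteq [p]$ and columns $Q \subseteq [q]$.
Under $\Phi$ we have $g = g^0F^{-1}$, where $g^0 = LuDE$ lies in $X_u$ and its $k$th column has $\sigma$-degree $\sigma_k$.
The minor equals $\sum_{Q'}\det g^0_{I\times Q'}\det(F^{-1})_{Q'\times Q}$.
In a nonzero term, $Q' \geq Q$ entrywise because $F^{-1}$ is lower triangular.
Also $|Q'\cap[q]| \leq r_u(p,q)$, so the $\Delta$ largest elements of $Q'$ exceed $q$.
Therefore $\sum_{Q'}\sigma_k \leq \sum_Q\sigma_k-\Delta^2$.
\end{proof}

\begin{lemma}
\label{lem:power}
Suppose the zero set of $J$ in $X_{u'} \times X_{v'}$ has codimension at least $k \geq 8$, and let $j = \lceil k/(2N\tau)\rceil$. Then
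\[
\liminf_{\tau\to0}\mass_\tau\big(J^j\,\C[X_{u'}\times X_{v'}]\big) \geq \pi_t(u')/2.
\]
\end{lemma}

\begin{proof}
By the hypothesis, $k$ generic linear combinations $f_1,\dots,f_k$ of the minors cut the dimension of $X_{u'} \times X_{v'}$ by $k$.
Complete them to a system of parameters using generic linear forms in $g$ and generic linear forms in $h$.
The coordinate ring is a finite module over the polynomial ring in these $d$ parameters.
It contains a free submodule, graded by the degrees in $g$ and in $h$, whose quotient has smaller dimension and so has mass tending to zero.
When the monomials in the parameters are weighted by $e^{-\tau\deg}$, their exponents multiplied by $\tau$ converge to independent exponential variables.
The variables belonging to $f_1,\dots,f_k$ have a common rate, which is less than $N$.
By Chebyshev's inequality their sum exceeds $k/(2N)$ with probability at least $1/2$.
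The corresponding monomials lie in $J^j$, so the claim follows from~\eqref{eq:mass}.
\end{proof}

\section{Proof of Results}
\label{sec:results}

\subsection{Proof of Theorem~\ref{thm:cauchy}}
\label{ssec:proof cauchy}
We keep the notation of Section~\ref{ssec:rigid}.
The implied constants below depend only on $t$ and $\kappa$.

Suppose that $\pi_t(u),\pi_t(u') \geq e^{-cN^2}$ and $r_{u'}(p,q)-r_u(p,q)>\varepsilon n$.
Take $\Delta = \lfloor\varepsilon n/2\rfloor$, and let $J$ be as in Section~\ref{ssec:ideal}.
The minors generating $J$ vanish at $u$, and they define the matrix Schubert variety of a permutation in $S_N$.
So their zero set in $X_{u'}$ is a union of varieties $X_{u^+}$ with $r_{u^+} \leq r_{u'}$ and $r_{u^+}(p,q) \leq r_{u'}(p,q)-\Delta-1$.
By Lemma~\ref{lem:rigid}, its codimension is at least $k = \lceil c_0N^2\rceil$.
Put
\[
\Xi = k\Delta^2/(2N) \geq c_3N^3,
\]
where $c_3>0$ depends only on $\varepsilon$ and the given sequences.
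Let $\delta>0$ be small, and assume $2c<\min(c_1,c_2)$.
We will reach a contradiction.

We first construct four large sets.
By the remark after~\eqref{eq:top}, each weight space of $\C[X_{u'}\times X_{v'}]$ is no larger than the corresponding weight space of $R$.
By Lemmas~\ref{lem:good} and~\ref{lem:power}, the part of $J^j\C[X_{u'}\times X_{v'}]$ with good scaled weight has mass at least $\pi_t(u')/4$ for small $\tau$.
This space is graded by weight and $\sigma$-degree.
Multiplied by $\tau$, these data lie in a compact convex set that is covered by $N^{O(N)}$ unit cubes.
Hence there is a compact convex set $P'$, inside a unit cube and with good weights, whose part of the space has mass at least $e^{-2cN^2}$ along a sequence $\tau \to 0$.
Choose $P$ for $\C[X_u\times X_v]$ in the same way.
Fix points $(W,s) \in P$ and $(W',s') \in P'$, and let $P_0,P'_0$ be the projections of $P,P'$ to the weights.
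Define
\begin{align*}
A &= \{\xi \in C_u : (W(\xi),\omega(\xi)) \in P\}, & B &= \{\xi \in C_u : W(\xi) \in P'_0,\ \omega(\xi) \leq s'+1-\Xi\},\\
A' &= \{\xi \in C_{u'} : (W(\xi),\omega(\xi)) \in P'\}, & B' &= \{\xi \in C_{u'} : W(\xi) \in P_0,\ \omega(\xi) \leq s+1\}.
\end{align*}
Lift a homogeneous basis of the part belonging to $P'$ to homogeneous elements of $J^j$.
The lifts are independent in $R$.
On their span, $\tau\val_{u'}$ takes values in $A'$ by~\eqref{eq:top}, and $\tau\val_u$ takes values in $B$ by Lemma~\ref{lem:slack}.
Counting lattice points as $\tau \to 0$ shows that $A'$ and $B$ have measure at least $e^{-2cN^2}$.
The part belonging to $P$ gives the same bound for $A$ and $B'$, using only~\eqref{eq:top}.

Now apply Lemma~\ref{lem:close} to $A$ and $B$, and use~\eqref{eq:omega} for the difference of the two resulting points.
Do the same for $A'$ and $B'$.
With $\dot W = W-W'$, we obtain
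\begin{align*}
s-s'+\Xi &\leq \sum_i\sigma_{u^{-1}(i)}\dot W^1_i+O(\delta N^3),\\
s'-s &\leq -\sum_i\sigma_{u'^{-1}(i)}\dot W^1_i+O(\delta N^3).
\end{align*}
Let $\alpha$ and $\beta$ be the block averages of $\dot W^1/N$ and $\dot W^3/N$.
As $W$ and $W'$ are good, $\alpha$ and $\beta$ have entries $O(1)$, and adding the two inequalities gives
\begin{equation}
\label{eq:sum}
c_3 \leq \frac1N\sum_i\frac{\sigma_{u^{-1}(i)}-\sigma_{u'^{-1}(i)}}{N}\,\alpha_i+O(\delta).
\end{equation}
We also have $\|\dot W^2\|_1 \leq 2\delta N^2$.
So~\eqref{eq:wires}, applied to the same two points of $A$ and $B$, gives
\begin{equation}
\label{eq:match}
\frac1N\sum_j|\alpha_{w(j)}-\beta_j| = O(\delta).
\end{equation}

It remains to use the positivity of $\mu$.
Restrict $\alpha$ and $\beta$ to the last $n$ indices, and regard them as step functions on $[0,1]$ with at most $m$ steps.
Since $w^{(n)}$ converges to $\mu$, equation~\eqref{eq:match} gives $\int|\alpha(x)-\beta(y)|\,d\mu = O(\delta)$ for large $n$.
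Let $\eta(\delta)$ be $\sqrt\delta$ plus the area of the set where the density of $\mu$ is less than $\sqrt\delta$.
Then $\eta(\delta) \to 0$ as $\delta \to 0$, and
\[
\iint|\alpha(x)-\beta(y)|\,dx\,dy = O(\eta(\delta)).
\]
So $\alpha$ is within $O(\eta(\delta))$ of a constant in $L^1[0,1]$.
The coefficients of the $\alpha_i$ in the sum~\eqref{eq:sum} are bounded by $1$, vanish for $i \leq b_n$, and add up to zero.
The constant therefore contributes nothing, and $c_3 = O(\eta(\delta))$.
This is false for small $\delta$. \qed

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}
\label{ssec:proof main}
We say an event is \emph{overwhelming} if its complement has probability at most $e^{-cn^2}$ for some $c>0$ and all large $n$.
We first treat a single time.

\begin{lemma}
\label{lem:one time}
For each $0<t<1$ there is a function $\gamma_t:[0,1]^2 \to [0,1]$, weakly increasing in both arguments and depending only on $\mu$ and $\kappa$, such that for every $\delta>0$ the event
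\[
\frac1n\sum_i\big|T_i(t)-\gamma_t(T_i(0),T_i(1))\big| \leq \delta
\]
is overwhelming.
\end{lemma}

\begin{proof}
We identify left factors of $1^{b_n}\times w^{(n)}$ with those of $w^{(n)}$.
For such a factor $u$, let $\theta_u$ be the empirical measure of the triples $\frac1n(i,u^{-1}(i),(w^{(n)})^{-1}(i))$.

Let $\theta$ be any subsequential limit of such measures, and let $(\mathsf X,\mathsf Z,\mathsf Y)$ have law $\theta$.
Two particles that do not cross in $w^{(n)}$ do not cross in $u$.
So if we let $\gamma(x,y)$ be the supremum of $z'$ over the points $(x',z',y')$ in the support of $\theta$ with $x'<x$ and $y'<y$, taking $\sup\emptyset = 0$, then
\[
\gamma(\mathsf X,\mathsf Y) \leq \mathsf Z \leq \gamma(\mathsf X+\eta,\mathsf Y+\eta) \qquad \mbox{for all } \eta>0.
\]
A function that is monotone in both arguments is continuous almost everywhere, so $\mathsf Z = \gamma(\mathsf X,\mathsf Y)$ almost surely.
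For almost every $x$, the function $\gamma(x,\cdot)$ is the increasing rearrangement of the conditional law of $\mathsf Y$ into that of $\mathsf Z$.
Thus $\theta$ is determined by $\mu$ and the law of $(\mathsf X,\mathsf Z)$.

Fix one pair of sequences with limits $\mu$ and $\kappa$.
Choose left factors that maximize $\pi_t$, so that $\pi_t \geq 1/N!$.
Let $\theta_t$ be a subsequential limit of their measures, and let $\gamma_t$ be the corresponding function.

Now take any sequences $w^{(n)}$ and $b_n$ with these limits.
Order the particles by the value of $\gamma_t(T_i(0),T_i(1))$, breaking ties by $i$.
Since $\gamma_t$ is monotone, this order only inverts pairs that cross in $w^{(n)}$, so it defines a left factor $u_n$.
Since $\gamma_t$ is continuous almost everywhere and $\gamma_t(\mathsf X,\mathsf Y)$ is uniform, $\theta_{u_n} \to \theta_t$.
The limiting permutons of the three permutations in~\eqref{eq:pi} are determined by $\theta_t$ and $\kappa$, and so are their lengths up to $o(n^2)$.
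Comparing with the maximizers through Lemma~\ref{lem:growth}, we get $\pi_t(u_n) = e^{-o(n^2)}$.

Let $k = \lfloor t\ell\rfloor$.
By~\eqref{eq:macdonald}, the first $k$ letters multiply to a given $u$ of length $k$ with probability
\[
\pi_t(u)\Big/\binom\ell kt^k(1-t)^{\ell-k} = O(n)\,\pi_t(u).
\]
There are at most $n!$ left factors.
By Theorem~\ref{thm:cauchy}, for each $\varepsilon>0$ it is overwhelming that this product satisfies $\max|r_u-r_{u_n}| \leq \varepsilon n$.
By compactness and the second paragraph, for small $\varepsilon$ and large $n$ this places $\theta_u$ in any prescribed neighborhood of $\theta_t$.
Finally, the function $|z-\gamma_t(x,y)|$ is bounded, and is continuous and zero $\theta_t$-almost everywhere.
\end{proof}

Next we show that few particles move abruptly.

\begin{lemma}
\label{lem:tight}
Let $\delta>0$, and let $L$ be large in terms of $\delta$ and $\kappa$.
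Cut the word into $L$ pieces at the steps $\lfloor j\ell/L\rfloor$.
It is overwhelming that all but $2\delta n$ particles take at most $2\delta n$ steps in every piece.
\end{lemma}

\begin{proof}
Let $n_{ij}$ be the number of steps in piece $j$ that increase the position of particle $i$.
A word is determined by the sequence of particles whose position increases.
Each piece has length $\ell_j \leq 2\ell/L$, so the number of words with a given array $(n_{ij})$ is at most
\[
\prod_j\ell_j!\Big/\prod_{i,j}n_{ij}! \leq \ell!\,(2e/L)^\ell\Big/\prod_{i,j}n_{ij}!.
\]
Each word has probability at most $N^\ell/\ell!$.
The array therefore has probability at most $\prod_{i,j}\big(2e^2N/(Ln_{ij})\big)^{n_{ij}}$, and every factor here is at most $e^{2eN/L}$.
If $\delta n$ of the entries are at least $\delta n$, the product is at most
\[
e^{2eNn}\big(2e^2N/(L\delta n)\big)^{\delta^2n^2} \leq e^{-n^2}
\]
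for large $L$.
There are at most $n^{nL}$ arrays.
The same argument applies to steps that decrease the position.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\gamma_0(x,y)=x$ and $\gamma_1(x,y)=y$.
Let $\Lambda^L$ be the law of the path that interpolates linearly between the values $\gamma_{j/L}(\mathsf X,\mathsf Y)$, where $(\mathsf X,\mathsf Y)$ has law $\mu$.
By Lemmas~\ref{lem:one time} and~\ref{lem:tight}, for each $\delta>0$ and each sufficiently large $L$, it is overwhelming that $\Lambda(a)$ is within $\delta$ of $\Lambda^L$ in the Prokhorov metric.
Hence the measures $\Lambda^L$ form a Cauchy sequence, and their limit $\Lambda_{\mu,\kappa}$ satisfies the stated bound.
Its marginal at the times $0,t,1$ is $\theta_t$, which gives the last assertion.
\end{proof}

We end with two consequences.
The first holds because uniformly random permutations converge in probability to Lebesgue measure.

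\begin{corollary}
Choose $w$ uniformly from $S_n$, and then choose $a$ from $\mathbb P_{w,b_n}$, where $b_n/n \to \kappa<\infty$.
Then $\Lambda(a)$ converges in probability to a deterministic measure that depends only on $\kappa$.
\end{corollary}

The second gives the analogues of the limits for permutation matrices and for swaps that were proposed or proved for sorting networks in~\cite{AHRV}.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, each permutation $s_{a_1}\cdots s_{a_{\lfloor t\ell\rfloor}}$ and the measure $\frac1\ell\sum_k\delta_{(k/\ell,\,a_k/n)}$ converge in probability to deterministic limits, which depend on the sequences only through $\mu$ and $\kappa$.
\end{corollary}

\begin{proof}
The permutations converge to the law of $(T(0),T(t))$ under $\Lambda_{\mu,\kappa}$.
The measure is, up to $O(1/n)$, the law of the crossing point of two random trajectories conditioned to cross.
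Let $T,T'$ be independent with law $\Lambda_{\mu,\kappa}$, conditioned on $T(0)<T'(0)$ and $T(1)>T'(1)$.
As limits of paths that cross once, they have a time $t^*$ with $T \leq T'$ before it and $T \geq T'$ after it.
Since $T(t)$ is uniform for each $t$, the two paths almost surely differ at all rational times, so $t^*$ is unique.
The crossing points therefore converge in law to $(t^*,T(t^*))$.
\end{proof}

\end{document}
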